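\documentclass[11pt]{amsart}
\title{The stable cohomology of Weierstrass strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
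\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\begin{abstract}
Let $S$ be a numerical semigroup of genus $g$ and weight $w$, and let $\cM^S_{g,1}$ be the moduli space of marked smooth curves with Weierstrass semigroup $S$. We compute $H^i(\cM^S_{g,1})$ whenever $g \geq 30(w+i+2)^{3/2}$. In this range the rational cohomology does not depend on $S$, and the preimage of $\cM^S_{g,1}$ in Teichm\"uller space has the integral cohomology of the unitary group. The main tool is a Lefschetz theorem for the Weierstrass stratification, which holds in the sharp range $w+i<g-1$.
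\end{abstract}

\maketitle

\section{Introduction} \label{s_intro}

A point $p$ on a smooth curve $C$ of genus $g$ determines a numerical semigroup, its \emph{Weierstrass semigroup}, which records the pole orders at $p$ of the regular functions on $C \setminus \{p\}$. It omits exactly $g$ positive integers $b_1 < \cdots < b_g$, the \emph{gaps}, and $w = \sum (b_i - i)$ is its \emph{weight}.

Prescribing the semigroup $S$ defines a locally closed stratum $\cM^S_{g,1}$ of $\cM_{g,1}$, which is locally the preimage of a Schubert cell of codimension $w$. The idea of studying moduli of curves through such loci goes back to Arbarello \cite{arb} and Mumford \cite{mum83}. The strata are, however, much less well understood than the space that they stratify. A component of the predicted dimension is known to exist when the weight, or more generally the effective weight, is less than $g$ \cite{eh,kom,pfl18}. Fuller descriptions have mostly relied on explicit models, available in low genus \cite{bul14,stevens} or for special semigroups, such as the Castelnuovo semigroups of \cite{pfl16}.

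In this paper we determine the cohomology of $\cM^S_{g,1}$ in low degree, for every semigroup whose weight is small compared to its genus. The result is the analog, for Weierstrass strata, of the theorems of Harer \cite{harer} and Madsen--Weiss \cite{mw}. Denote by $\psi$ the cotangent class at the marked point, by $\kappa_j$ the kappa classes pulled back from $\cM_g$, and by $\cT_{g,1}$ the Teichm\"uller space.

\begin{thm} \label{t_intro}
Let $S$ be a numerical semigroup of genus $g$ and weight $w$, let $k \geq 0$, and suppose that $g \geq 30(w+k+2)^{3/2}$. Then $\cM^S_{g,1}$ is irreducible of codimension $w$, and the following hold in degrees at most $k$.
\begin{enumerate}
\item The rational cohomology ring of $\cM^S_{g,1}$ is
$$
\QQ[\psi]/(\psi^2) \ \otimes\ \QQ[\kappa_2,\kappa_4,\kappa_6,\dots]\ \otimes\ \Lambda[\beta_7,\beta_{11},\beta_{15},\dots],
$$
where the last factor is an exterior algebra and $\beta_j$ has degree $j$.
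\item The preimage of $\cM^S_{g,1}$ in $\cT_{g,1}$ has the integral cohomology of the unitary group $U(g)$.
\end{enumerate}
\end{thm}

The isomorphism in (2) is induced by a generalized Wronskian: the invertible matrix formed by the Taylor coefficients at $p$, of orders $b_1-1,\dots,b_g-1$, of a basis of holomorphic differentials. We prove a more precise statement, with arbitrary local coefficients, as Theorem \ref{t_main}.

For closed loci we obtain a sharp range. Given any sequence of positive integers $b = (b_1 < \cdots < b_g)$, of weight $w = \sum(b_i - i)$, let $\cW_b \subseteq \cM_{g,1}$ be the locus where the $i$th gap is at least $b_i$ for all $i$. For $1 \leq r \leq n \leq g$, let $\cG^r_n$ be the space of triples $(C,p,V)$, where $V$ is an $r$-dimensional subspace of $H^0(\cO_C(np))/\CC$. Taking principal parts embeds $\cG^r_n$ in the Grassmann bundle $\Gr(r,\cO(np)/\cO)$ over $\cM_{g,1}$.

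\begin{thm} \label{t_closed}
Let $g \geq 3$.
\begin{enumerate}
\item If $b$ has weight at most $g-2$, then the preimage of $\cW_b$ in $\cT_{g,1}$ is nonempty and connected.
\item The restriction map $H^i(\Gr(r,\cO(np)/\cO)) \to H^i(\cG^r_n)$, with any local coefficients, is bijective for $i < g-1-r(g-n+r)$ and injective for $i = g-1-r(g-n+r)$.
\end{enumerate}
\end{thm}

For example, the Hurwitz space $\cG^1_n$ of functions of degree at most $n$ with a single pole has the cohomology of a $\PP^{n-1}$-bundle over $\cM_{g,1}$ in degrees less than $n-2$. The following cases show that bounds on the weight are needed.

\begin{enumerate}
\item For $b = (1,3,4,\dots,g+1)$, of weight $g-1$, the locus $\cW_b \cong \cG^1_2$ consists of hyperelliptic Weierstrass points. Its preimage in $\cT_{g,1}$ is disconnected, so neither range in Theorem \ref{t_closed} can be increased by one.
\item For $b = (1,2,\dots,g-1,2g-1)$, also of weight $g-1$, the locus $\cW_b$ itself has three components when $g \geq 4$; see \cite{bul13}.
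\item In larger weight, $\cM^S_{g,1}$ can have components of different dimensions \cite{pfl16}.
\end{enumerate}

The proofs compare the Taylor expansion map on holomorphic differentials with the space of all linear maps between the same two bundles. We show that this comparison obeys a Lefschetz theorem (Theorem \ref{t_lefschetz}), as though $\cM_{g,1}$ were a projective variety of dimension $g-1$ and the space of maps were an ample bundle. Neither is true. Noncompactness costs up to $2g-2$ directions in a Morse index estimate, and the curvature of the Hodge bundle, which has the wrong sign, costs up to $g$ more. Together these would leave nothing. The key point is that the two losses never occur in full at the same place: the first is large only near curves of small geometric genus, where the second is small. To pass to open strata we also need transversality outside high codimension, which we deduce from Harer stability and a calculation on nodal curves.

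The closest earlier results concern strata of differentials, where Tosteson \cite{tost} and Chen--Larson \cite{cl} have proved stability theorems in the presence of many simple zeros. The classes of Weierstrass cycles in $H^*(\cM_{g,1})$ were studied through Schubert calculus by Liou and Schwarz \cite{ls}. The Lefschetz argument follows the pattern of Griffiths \cite{grif}, Fulton--Lazarsfeld \cite{fl} and Goresky--MacPherson \cite{gm}. The use of pencils of differentials in Section \ref{ss_class} is akin to that of Colombo and Pirola \cite{cp}. We do not expect the exponent $3/2$ to be optimal, and we do not settle the conjecture of \cite{pfl18} on all strata of codimension less than $g$; see Section \ref{s_range}.

\section*{Conventions}

The base field is $\CC$, and $g \geq 3$. Calligraphic letters denote moduli stacks, whose cohomology is that of the associated orbifold; $M_g$ and $\overline{M}_g$ are coarse spaces. A \emph{local system} is a locally constant sheaf of abelian groups, not necessarily finitely generated. A map of graded groups is a \emph{$k$-equivalence} if it is bijective in degrees less than $k$ and injective in degree $k$.

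The Levi form of a function $f$ is denoted $\Lev(f)$. We describe a Hermitian metric on a $\QQ$-line bundle by its \emph{potential} $\varphi = -\log \|e\|^2$, where $e$ is a local frame. The curvature is $\Lev(\varphi)$, and the difference of two potentials is a function.

\section{Weierstrass strata as degeneracy loci} \label{s_setup}

Let $\EE$ be the Hodge bundle on $\cM_{g,1}$, and write $\psi$ also for the cotangent line bundle. Let $J_m$ be the bundle with fiber $H^0(K_C/K_C(-mp))$. There are exact sequences
$$
0 \to \psi^{m+1} \to J_{m+1} \to J_m \to 0.
$$
Let $F_m$ be the total space of $\Hom(\EE,J_m)$, and let $\sigma_m: \cM_{g,1} \to F_m$ be the section given by Taylor expansion. By Riemann--Roch, the rank of $\sigma_m$ at $(C,p)$ is the number of gaps that are at most $m$.

\begin{defn}
The \emph{Schubert strata} of $F_m$ are the loci on which the induced maps $\EE \to J_1, \dots, \EE \to J_m$ have prescribed ranks. For $b = (b_1 < \cdots < b_g)$ with $1 \leq b_i \leq 2g$, let $\Sigma_b \subset F_{2g}$ be the stratum on which the rank increases exactly at $b_1,\dots,b_g$.
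\end{defn}

In a local trivialization, the Schubert strata are given by the orbits, on a space of matrices, of the product of $\GL_g$ and a triangular group. They therefore form a Whitney stratification. A fiber of $\Sigma_b$ over $\cM_{g,1}$ consists of the injective maps whose image lies in a certain Schubert cell, and the codimension of $\Sigma_b$ is the weight of $b$. We have $\sigma_{2g}^{-1}(\overline{\Sigma}_b) = \cW_b$, and $\sigma_{2g}^{-1}(\Sigma_b) = \cM^S_{g,1}$ if $b$ is the gap sequence of $S$.

\begin{lemma} \label{l_frame}
The stratum $\Sigma_b$ is homotopy equivalent, over $\cM_{g,1}$, to the $\GL_g$-bundle $\Isom(\EE, \psi^{b_1} \oplus \cdots \oplus \psi^{b_g})$.
\end{lemma}
\begin{proof}
Choose a $C^\infty$ splitting $J_{2g} \cong \psi \oplus \cdots \oplus \psi^{2g}$, and project to the summands indexed by $b$. This maps $\Sigma_b$ to the bundle of isomorphisms, as a fiber bundle whose fiber is the Schubert cell.
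\end{proof}

\subsection{Obstructions} \label{ss_ob}
Let $J$ be the space of jets of length $2g$ of a line bundle at a smooth point $p$ of a curve, and let $J^{\geq m}$ consist of the jets vanishing to order at least $m$. Let $E \subset J$ have dimension $g$. A \emph{conormal vector} for $E$ is an endomorphism $\alpha$ of $J$ such that
$$
\alpha(J) \subseteq E, \qquad \alpha(E) = 0, \qquad \alpha(J^{\geq m}) \subseteq J^{\geq m+1} \mbox{ for all } m.
$$
Under the trace pairing with $\Hom(E,J/E)$, these form the conormal space of the Schubert cell through $E$. In a basis adapted to $E$ and to the filtration, they are the matrices supported on a Young diagram, whose size is the codimension of the cell.

If $(C,p)$ is an irreducible stable marked curve of genus $g$, we may take $E = H^0(K_C)$, where $K_C$ is the dualizing sheaf. A first-order deformation of $(C,p)$, with a local coordinate at $p$, gives an element $\dot{E} \in \Hom(E,J/E)$. The number $\tr(\alpha \dot{E})$ does not depend on the coordinate.

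\begin{defn}
An \emph{obstruction} at $(C,p)$ is a nonzero conormal vector $\alpha$ such that $\tr(\alpha \dot{E}) = 0$ for all first-order deformations. Let $\Ob \subseteq \cM_{g,1}$ be the locus of smooth marked curves that have an obstruction.
\end{defn}

Having an obstruction, or one of rank at most a given number, is a closed condition on irreducible stable marked curves. Away from $\Ob$, the section $\sigma_{2g}$ is transverse to all Schubert strata.

\subsection{Depth} \label{ss_depth}
By a \emph{complex} on a variety $X$ we mean a bounded complex $\cK$ of sheaves of abelian groups, whose cohomology sheaves are local systems on the strata of an algebraic Whitney stratification. It has \emph{depth at least $n$} if, for the inclusion $\iota$ of each stratum $Z$, the complex $\iota^! \cK$ has no cohomology in degrees less than $n - \dim Z$. Equivalently, $\cK[n]$ lies in nonnegative perverse degrees. This is a local condition, so it makes sense on stacks. We use the following standard facts, which need no finiteness hypothesis on stalks; see \cite[Chapters 5 and 6]{sch} and \cite[\S 10.3]{ks}.

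\begin{enumerate}[(D1)]
\item A local system on a smooth variety of dimension $n$ has depth at least $n$. So does its derived direct image under a locally closed embedding, or under a proper semismall map.
\item Restriction to a subvariety locally defined by $r$ equations lowers depth by at most $r$.
\item If $\cK$ has depth at least $n$ and $Z \subset X$ is a closed subvariety, then $H^i(X,\cK) \to H^i(X \setminus Z,\cK)$ is bijective for $i < n - \dim Z - 1$.
\item Let $\cK$ have depth at least $n$. If a proper stratified Morse function has a critical point on a stratum $Z$, of index $\mu$ along $Z$, then the relative cohomology contributed by that point vanishes in degrees less than $\mu + n - \dim Z$.
\end{enumerate}

\section{Analysis near the boundary of $\Mb_g$} \label{s_boundary}

Fix a finite Galois \'etale cover $M \to \cM_g$ having a smooth projective compactification $\widehat{M}$, with simple normal crossings boundary, that maps to $\Mb_g$. Such a cover exists by \cite{loo94}. Let $B \to M$ be the universal curve, a finite Galois \'etale cover of $\cM_{g,1}$.

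Give $\EE$ the Hodge metric. For $x \in B$ and a nonzero $\omega \in \EE_x$, let $\Theta_\omega$ be the Hermitian form on $T_xB$ obtained by evaluating the curvature of $\EE$ on the unit vector $\omega/\|\omega\|$. Let $\tau$ be a period matrix, and write $\omega$ as a column vector in the normalized basis. Then $\|\omega\|^2 = \omega^* (\operatorname{Im} \tau) \omega$, and
\begin{equation} \label{eq_curv}
\Theta_\omega(\xi) = \frac{(\dot{\tau}\omega)^* (\operatorname{Im}\tau)^{-1} (\dot{\tau}\omega)}{4 \|\omega\|^2}, \qquad \dot{\tau} = d\tau(\xi).
\end{equation}
In particular $\Theta_\omega$ is semipositive of rank at most $g$. The goal of this section is the following.

\begin{prop} \label{p_metric}
There are a metric on $\psi|_B$ with positive definite curvature $\Omega$, a smooth proper function $\phi: B \to [0,\infty)$, and a constant $T_0$, with the following property. For all $x \in B$ and nonzero $\omega \in \EE_x$, there is a complex subspace $G \subseteq T_xB$ of codimension at most $2g-2$ such that
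\begin{enumerate}
\item $\Omega - \Theta_\omega$ is positive definite on $G$, and
\item if $\phi(x) \geq T_0$, then $\Lev(\phi) \leq 0$ on $G$.
\end{enumerate}
\end{prop}

The \emph{type} of a stable curve is the multiset $\{g_1,\dots,g_s\}$ of the positive geometric genera of its components. Let $Z_e \subseteq \overline{M}_g$ be the locus where
$$
\sum (2g_i - 1) \leq e.
$$
Any degeneration that changes the type strictly lowers this sum. Hence $Z_e$ is closed, and the curves of any one type in $Z_e \setminus Z_{e-1}$ form an open and closed subset of it. We have $Z_{-1} = \emptyset$, while $Z_{2g-2}$ is the whole boundary. Near $Z_e$, condition (1) will cost $e$ dimensions and condition (2) will cost $2g-2-e$.

We use three positivity theorems.
\begin{enumerate}[(P1)]
\item On $\Mb_{h,n}$ the cotangent classes $\psi_j$ are nef, and the class $\kappa = 12\lambda - \delta + \sum \psi_j$ is ample, where $\delta$ is the total boundary. This class is $\psi_n$ plus the pullback of the corresponding class on $\Mb_{h,n-1}$ \cite[Chapters XIII, XIV and XVII]{acg}.
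\item For $h \geq 2$, the class $\psi$ is big on every subvariety of $\Mb_{h,1}$ that meets $\cM_{h,1}$ \cite[Theorem 0.4]{keel}.
\item Let $L$ be nef and $A$ ample on a projective scheme. Suppose that $L$ is big on every subvariety that meets an open set $U$. Then for small rational $\eps > 0$, a multiple of $L - \eps A$ is generated by global sections over $U$ \cite[Theorem 1.4]{birkar}.
\end{enumerate}

\subsection{The curvature of the Hodge bundle}

\begin{lemma} \label{l_hodge}
There are a metric on $\psi|_B$ with positive definite curvature $\Omega$, and open neighborhoods $N_e$ of $Z_e$ for $0 \leq e \leq 2g-2$, with the following property. If $x \in B$ lies over $N_e$ and $\omega \in \EE_x$ is nonzero, then $\Omega - \Theta_\omega$ is positive definite on a subspace of codimension at most $e$.
\end{lemma}
\begin{proof}
Fix a K\"ahler metric on $\widehat{M}$, and let $|\xi|$ denote the length of the image in $\widehat{M}$ of a tangent vector $\xi$ to $B$. Apply (P2) and (P3) on the stable curve over $\widehat{M}$. They give a metric on $\psi|_B$ whose curvature is positive definite, and is at least a positive constant times $|\xi|^2$.

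Let $s_j$ be sections defining the boundary components of $\widehat{M}$, with smooth norms chosen so that $u_j = -\log\|s_j\|^2 \geq 1$. Then
$$
\Lev(-u_j^{1/2}) = \tfrac14 u_j^{-3/2} |\partial u_j|^2 - \tfrac12 u_j^{-1/2} \Lev(u_j),
$$
and $\Lev(u_j)$ is bounded by a constant times $|\xi|^2$. Add a small multiple of $-\sum u_j^{1/2}$ to the potential. The new curvature $\Omega$ is still positive definite. Near a point $z \in \widehat{M}$ where the boundary is $t_1 \cdots t_r = 0$, with all $t_j(z) = 0$, it satisfies
\begin{equation} \label{eq_Omega}
\Omega(\xi) \gtrsim |\xi|^2 + \sum_j \frac{|dt_j(\xi)|^2}{|t_j|^2 \, y_j^{3/2}}, \qquad y_j = -\log|t_j|.
\end{equation}
Here and below, $\gtrsim$ and $\lesssim$ denote inequalities up to positive constants, valid near $z$.

Let $\gamma$ be the geometric genus of the stable curve over $z$. In a suitable symplectic basis, the period matrix has the standard form \cite{nam}
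$$
\tau = \tau_0(t) + \sum_j \frac{\log t_j}{2\pi i} \begin{pmatrix} 0 & 0 \\ 0 & Q_j \end{pmatrix}.
$$
Here $\tau_0$ is holomorphic near $z$, and the upper left $\gamma \times \gamma$ block of $\operatorname{Im}\tau_0$ is positive definite. The $Q_j$ are constant positive semidefinite matrices of size $g - \gamma$, with positive definite sum. Put $Q = \sum y_j Q_j$ and $y = \min y_j$. Then $Q \gtrsim y I$, and so $\operatorname{Im}\tau$ is comparable to the block diagonal matrix with blocks $I$ and $Q$. Also $0 \leq Q^{-1/2} Q_j Q^{-1/2} \leq y_j^{-1} I$.

Suppose that $\|\omega\| = 1$, and let $\omega''$ consist of the last $g-\gamma$ coordinates of $\omega$. Both $\omega$ and $Q^{1/2}\omega''$ are bounded. Impose on $\xi$ the $\gamma$ linear conditions that the first $\gamma$ coordinates of $\dot{\tau}\omega$ vanish. The remaining coordinates are
$$
\sum_j \frac{dt_j(\xi)}{2\pi i\, t_j} Q_j \omega'' + O(|\xi|),
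$$
so equation (\ref{eq_curv}) gives
$$
\Theta_\omega(\xi) \lesssim \frac{|\xi|^2}{y} + \sum_j \frac{|dt_j(\xi)|^2}{|t_j|^2\, y_j^2}.
$$
By (\ref{eq_Omega}), the right side is $O(y^{-1/2})\,\Omega(\xi)$. Hence, over a neighborhood of $z$, the form $\Omega - \Theta_\omega$ is positive definite on a subspace of codimension at most $\gamma$.

If $z$ lies over $Z_e$, then $\gamma = \sum g_i \leq e$. Since $\widehat{M} \to \overline{M}_g$ is proper, the neighborhoods of all such $z$ cover the preimage of a neighborhood of $Z_e$.
\end{proof}

\subsection{An exhaustion function}
Regard $-\delta$ as a $\QQ$-line bundle on $\overline{M}_g$, and fix a smooth reference potential on it.

\begin{lemma} \label{l_layer}
For $0 \leq e \leq 2g-2$, the restriction of $-\delta$ to $Z_e \setminus Z_{e-1}$ has a smooth strictly plurisubharmonic potential $\rho$, whose difference with the reference potential tends to $+\infty$ along $Z_{e-1}$.
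\end{lemma}
\begin{proof}
It suffices to consider the locus $Y$ of curves of one type $\{g_1,\dots,g_s\}$. Let $R$ be the quotient of $\prod \overline{M}_{g_i}$ by the permutations of equal factors, where $\overline{M}_1$ means $\overline{M}_{1,1}$. Let $D$ be the effective $\QQ$-Cartier divisor on $R$ that pulls back to the sum of the classes $\delta$ of the factors.

For each stable graph $\Gamma$ of this type, the product $\Mb_\Gamma = \prod_v \Mb_{g_v,n_v}$ has a finite map to $\overline{M}_g \times R$. Let $\overline{Y}$ be the reduced union of the images. Then $\overline{Y} \setminus D$ is the graph of the natural map $Y \to R$. Locally, $Y$ is a finite quotient of a union of coordinate subspaces, and the map is holomorphic on each subspace. It is therefore holomorphic on $Y$, and we may identify $\overline{Y} \setminus D$ with $Y$.

Put $L = D - \delta$ on $\overline{Y}$. We claim that $L$ is nef, and big on every subvariety meeting $Y$. This may be checked on each $\Mb_\Gamma$. There $-\delta$ pulls back to $\sum_v (\kappa_v - 12\lambda_v)$, where $\kappa_v$ is the ample class of (P1) on the factor indexed by $v$. Hence
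$$
L = \sum_{g_v \leq 1} \kappa_v + \sum_{g_v \geq 2} (\kappa_v - \kappa'_v),
$$
where $\kappa'_v$ is the pullback of $12\lambda - \delta$ from $\Mb_{g_v}$. Since $e \leq 2g-2$, every $n_v$ is positive. So, for $g_v \geq 2$, (P1) expresses $\kappa_v - \kappa'_v$ as a sum of nef classes, one of which is the pullback $\psi_v$ of the cotangent class of $\Mb_{g_v,1}$. Thus $L$ and $L - \sum \psi_v$ are nef, the sum being over $g_v \geq 2$. For large $N$, write
$$
(N+1) L = \Big(L + \sum \kappa'_v\Big) + \sum (N\psi_v - \kappa'_v) + N\Big(L - \sum \psi_v\Big).
$$
The first term is ample and the last is nef. By (P2), the middle term is effective on any given subvariety not contained in $D$, once $N$ is large. This proves the claim.

By (P3), there are an integer $m$ and an ample $A$ such that $mL - A$ is generated over $Y$ by sections $f_i$. Let $\varphi_1 = \log \sum |f_i|^2$. By the Nullstellensatz, $\varphi_1 \geq a \log|s_D|^2 - O(1)$ locally on $\overline{Y}$, for some constant $a$, where $s_D$ is an equation of $D$. Choose $N > a$, and let $\varphi_2$ be a smooth strictly plurisubharmonic potential on the ample class $NL + A$. Then
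$$
\rho = \frac{\varphi_1 + \varphi_2}{m+N} - \log|s_D|^2
$$
is a potential on $(L-D)|_Y = -\delta|_Y$ with the required properties.
\end{proof}

\begin{lemma} \label{l_patch}
For $0 \leq e \leq 2g-2$, there is a smooth potential $\varphi_e$ for $-\delta$ on a neighborhood $U_e$ of $Z_e$, with the following property. For each $x \in B$ over $U_e$, there is some $d \leq e$ such that $x$ lies over $N_d$, and $\Lev(\varphi_e) \geq 0$ on a subspace of $T_xB$ of codimension at most $e-d$.
\end{lemma}
\begin{proof}
We use induction on $e$, starting from $U_{-1} = \emptyset$. Choose a neighborhood $U'$ of $Z_{e-1}$ that is relatively compact in $U_{e-1}$. Take $\rho$ as in Lemma \ref{l_layer}, and subtract a constant so that $\rho < \varphi_{e-1} - 3$ on $Z_e \cap \partial U'$. Then choose a neighborhood $U''$ of $Z_{e-1}$, relatively compact in $U'$, such that $\rho > \varphi_{e-1} + 3$ on $Z_e \cap \partial U''$.

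There is a smooth plurisubharmonic potential $\tilde{\rho}$ on a neighborhood $V$ of the compact set $Z_e \setminus U''$, differing from $\rho$ by less than $1$ on that set. This is Richberg's construction \cite{rich}. Cover the set by finitely many open sets $V'_i \Subset V_i$, such that $\rho$ has a strictly plurisubharmonic extension $\rho_i$ near $\overline{V}_i$. Choose smooth functions $\theta_i$ equal to $1$ on $V'_i$ and to $-1$ near $\partial V_i$. For small $\eps$, let $\tilde{\rho}$ be a regularized maximum of the $\rho_i + \eps \theta_i$. The $\rho_i$ agree on $Z_e$, so if $V$ is thin enough then the $i$th term does not affect the maximum near $\partial V_i$.

Let $\mu(s,t)$ be a regularized minimum: a smooth function, nondecreasing in each variable, that satisfies $\mu(s+u,t+u) = \mu(s,t) + u$ and equals $\min(s,t)$ when $|s-t| \geq 1$. Define
$$
\varphi_e = \begin{cases}
\varphi_{e-1} & \mbox{on } U'', \\
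\mu(\varphi_{e-1},\tilde{\rho}) & \mbox{on } V \cap (U' \setminus U''), \\
\tilde{\rho} & \mbox{on } V \setminus U'.
\end{cases}
$$
After $V$ is shrunk, these formulas agree near $\partial U'$ and $\partial U''$. They define a smooth potential on $U_e = (U'' \cup V) \cap N_e$.

In the first region the property is inherited from $\varphi_{e-1}$, and in the third it holds with $d = e$. In the second, $\Lev(\varphi_e)$ is a convex combination of $\Lev(\varphi_{e-1})$ and $\Lev(\tilde{\rho})$ on the kernel of $\partial(\varphi_{e-1} - \tilde{\rho})$. So we may keep the same $d$ as for $\varphi_{e-1}$, and the codimension grows by at most one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_metric}]
Let $s$ be a local equation of $\delta$. Then $\phi = -\varphi_{2g-2} - \log|s|^2$ is a well-defined function outside a compact subset of $M_g$, and it tends to $+\infty$ at the boundary. Pull it back to $B$, and extend it smoothly after modifying it on a compact set. Where $\phi$ is large, intersect the subspaces given by Lemmas \ref{l_hodge} and \ref{l_patch}. The codimension is at most $d + (2g-2-d)$. Elsewhere take $G = \ker \Theta_\omega$, which has codimension at most $g \leq 2g-2$.
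\end{proof}

\section{A Lefschetz theorem} \label{s_lefschetz}

We first treat a single Taylor coefficient.

\begin{prop} \label{p_oneRow}
Let $F$ be the total space of $\EE^* \otimes \psi^m$ on $\cM_{g,1}$, where $m \geq 1$. Let $\cK$ be a complex on $F$ of depth at least $\dim F - w$. Then restriction to the zero section,
$$
H^*(F,\cK) \to H^*(\cM_{g,1}, \cK|_{\cM_{g,1}}),
$$
is a $(g-1-w)$-equivalence.
\end{prop}
\begin{proof}
Let $\cQ$ be obtained by restricting $\cK$ to the complement of the zero section and extending by zero. We must show that $H^i(F,\cQ) = 0$ for $i < g-w$. By the Hochschild--Serre spectral sequence, we may pull everything back to $B$. Choose a Whitney stratification of $F$ adapted to $\cQ$, in which the zero section is a union of strata, and use the metrics of Proposition \ref{p_metric}.

The critical values of $\phi$ on the strata of the zero section form a closed set of measure zero. Choose an interval $[T,T']$ disjoint from this set, with $T > T_0$ as large as we please. Let $\eta: (-\infty,T') \to [0,\infty)$ be a smooth function that vanishes on $(-\infty,T]$, has positive derivative on $(T,T')$, and tends to infinity at $T'$. On the open set $F^\circ \subset F$ where $\phi < T'$, consider the proper function
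$$
f(v) = \|v\|^2 + \eta(\phi).
$$
Fix regular values $0 < a < a'$ of $f$, in the stratified sense. The stratified critical points in $f^{-1}[a,a']$ form a compact set $\Xi$. By the choice of $[T,T']$, this set is disjoint from the zero section.

Let $v \in \Xi$ lie over $x \in B$. The line spanned by $v$ corresponds, through the metric, to a line $\CC\omega \subset \EE_x$. Let $G$ be given by Proposition \ref{p_metric}, and let $\widetilde{G} \subset T_vF$ be its horizontal lift for the Chern connection. It has codimension at most $3g-2$. On $\widetilde{G}$ we have $\partial f = \eta' \partial\phi$, and
$$
\Lev(f) = -\|v\|^2 (m\Omega - \Theta_\omega) + \eta' \Lev(\phi) + \eta'' |\partial\phi|^2.
$$
The first term is negative definite, and the second is nonpositive. Moreover $\eta'' = 0$ wherever $\eta' = 0$. Hence $\Lev(f) - N|\partial f|^2$ is negative definite on $\widetilde{G}$ for large $N$. By compactness, there is one $N$ such that the Levi form of $-e^{-Nf}$ has at most $3g-2$ nonnegative eigenvalues at each point near $\Xi$.

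Perturb $-e^{-Nf}$ near $\Xi$, slightly in the $C^2$ topology, to a stratified Morse function \cite[I.2.2]{gm}. The eigenvalue bound persists. At a critical point on a stratum $Z$, the Levi form along $Z$ thus has at least $\dim Z - (3g-2)$ negative eigenvalues, so the real Hessian has at least as many. Since $\dim F = 4g-2$, it follows from (D4) that
$$
H^i\big(\{f \leq a'\}, \{f \leq a\}; \cQ\big) = 0 \quad \mbox{for } i < (4g-2-w) - (3g-2) = g-w.
$$
As $a \to 0$, the compact sets $\{f \leq a\}$ shrink to a subset of the zero section, where $\cQ$ vanishes. Hence $H^i(\{f \leq a'\},\cQ) = 0$ for $i < g-w$. Let $a' \to \infty$, and then $T' \to \infty$. The Milnor exact sequence for an increasing union gives the same vanishing on $F^\circ$, and then on $F$.
\end{proof}

Applying the proposition to one Taylor coefficient at a time causes no further loss.

\begin{thm} \label{t_lefschetz}
Let $\cK$ be a complex on $F_m$ whose cohomology sheaves are locally constant on the Schubert strata, of depth at least $\dim F_m - w$. Then
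$$
H^*(F_m,\cK) \to H^*(\cM_{g,1},\sigma_m^*\cK)
$$
is a $(g-1-w)$-equivalence.
\end{thm}
\begin{proof}
There is nothing to prove for $m = 0$. Suppose that the theorem holds for $m$, let $\cK$ be given on $F_{m+1}$, and let $\pi: F_{m+1} \to F_m$ be the projection.

Locally on $\cM_{g,1}$, a coordinate at the marked point and a frame of $\EE$ identify $F_{m+1}$ with $F_m \times \CC^g$. Scaling the second factor preserves the Schubert strata. By the contraction lemma for conic sheaves \cite[Proposition 3.7.5]{ks}, $R\pi_*\cK$ is locally the restriction of $\cK$ to $F_m \times \{0\}$, and its formation commutes with base change. In particular its cohomology sheaves are locally constant on the Schubert strata, and it has depth at least $\dim F_m - w$ by (D2).

Let $F' = \pi^{-1}(\sigma_m(\cM_{g,1}))$. The inductive hypothesis, applied to $R\pi_*\cK$, says that $H^*(F_{m+1},\cK) \to H^*(F',\cK|_{F'})$ is a $(g-1-w)$-equivalence. Now $F'$ is an affine bundle over $\cM_{g,1}$. Taking $\sigma_{m+1}$ as its origin identifies it with $\EE^* \otimes \psi^{m+1}$. By (D2), $\cK|_{F'}$ has depth at least $\dim F' - w$. So Proposition \ref{p_oneRow} shows that restriction from $F'$ to $\sigma_{m+1}$ is also a $(g-1-w)$-equivalence.
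\end{proof}

\section{Analysis on nodal curves} \label{s_nodal}

Theorem \ref{t_lefschetz} requires no transversality. To apply it to open strata, we need the following estimate.

\begin{prop} \label{p_ob}
If $k \geq 2$ and $g \geq 30k^{3/2}$, then $\Ob$ has codimension at least $k$ in $\cM_{g,1}$.
\end{prop}

We will show that a component of smaller codimension would have nonzero cohomology class, and then that every homology class of the relevant degree can be moved away from it.

\subsection{Classes of subvarieties} \label{ss_class}

\begin{lemma} \label{l_pencil}
Let $C$ be a non-hyperelliptic smooth curve of genus $g$, and let $N \subset H^0(2K_C)$ have dimension at most $g-2$. For general $\omega_1,\omega_2 \in H^0(K_C)$, the space $\omega_1 H^0(K_C) + \omega_2 H^0(K_C)$ has dimension $2g-1$ and meets $N$ trivially.
\end{lemma}
\begin{proof}
The dimension is given by the base point free pencil trick. Fix a general $\omega_1$, with zeros $z_1,\dots,z_{2g-2}$. These include $g-1$ general points, so no nonzero element of $N$ vanishes at all of them. Evaluation at $z_i$ defines a linear form $\ell_i$ on $\PP = \PP(H^0(K_C)/\omega_1) \cong \PP^{g-2}$. By the general position theorem \cite[\S III.1]{acgh}, the hyperplanes $\ell_i = 0$ have normal crossings.

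For nonzero $q \in N$, put $q_i = \res_{z_i}(q/\omega_1)$. These numbers sum to zero and are not all zero. So $\zeta_q = \sum q_i \, d\log \ell_i$ is a logarithmic form on $\PP$, with poles along the hyperplanes for which $q_i \neq 0$. As a section of the logarithmic cotangent bundle of that divisor, it vanishes nowhere on the divisor. Its zero locus is therefore both complete and affine, hence finite. As $[q]$ varies in $\PP N$, these zeros sweep out a set of dimension at most $g-3$. Choose $[\omega_2]$ outside this set and outside the hyperplanes.

Suppose that $q = \omega_1\eta_1 + \omega_2\eta_2$ is a nonzero element of $N$. For every $\eta \in H^0(K_C)$,
$$
\sum_i q_i \frac{\eta(z_i)}{\omega_2(z_i)} = \sum_i \res_{z_i} \frac{q\eta}{\omega_1\omega_2} = \sum_i \res_{z_i} \frac{\eta_2\eta}{\omega_1} = 0.
$$
This says that $\zeta_q$ vanishes at $[\omega_2]$, a contradiction.
\end{proof}

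\begin{lemma} \label{l_class}
An irreducible closed subvariety $X \subseteq \cM_{g,1}$ of codimension $c \leq g-3$ has nonzero class in $H^{2c}(\cM_{g,1},\QQ)$.
\end{lemma}
\begin{proof}
Let $A$ be a Fubini--Study form on $\overline{M}_{g,1}$, and let $e = \dim X - (2g-1)$. If $[X] = 0$, then the class of $\overline{X}$ in $\Mb_{g,1}$ is a sum of pushforwards from the normalized boundary divisors \cite[8.2.8]{del}. The class $\lambda_g\lambda_{g-1}$ vanishes on these \cite{faber}. So it suffices to show that $\int_{\overline{X}} \lambda_g \lambda_{g-1} A^e \neq 0$. This number may be computed by integrating over $X$, using the Chern forms of the Hodge metric; see \cite{mum77} and \cite[Theorem 5.20]{kol}.

Over Siegel space, let $\Fl$ be the bundle of flags $L_1 \subset L_2 \subset \EE$ of dimensions $1$ and $2$. Regarding these as subspaces of the constant symplectic space $\CC^{2g}$ maps $\Fl$ onto an open subset $\cD$ of an isotropic flag variety. This map embeds each fiber of $\Fl$. The domain $\cD$ has dimension $4g-4$, and $\Sp(2g,\RR)$ acts transitively on it. The Hodge metrics on $L_1$ and $L_2/L_1$ come from $\cD$, so their Chern forms $x_1,x_2$ give an invariant form $\nu = x_1^{2g-1} x_2^{2g-3}$ of top degree on $\cD$.

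The integral of $\nu$ along the fibers of $\Fl$ is an invariant form on Siegel space. On a compact quotient its class is $\pm(s_g s_{g-1} - s_{g+1}s_{g-2})$, where $\sum s_j = c(\EE)^{-1} = c(\EE^*)$. This equals $\pm\lambda_g\lambda_{g-1}$, which is nonzero by Hirzebruch proportionality. Thus $\nu$ is, up to sign, a volume form on $\cD$. Since invariant forms are harmonic, its fiber integral equals $\pm c_g(\EE) c_{g-1}(\EE)$ as a form.

The number that we want is therefore $\pm\int_{\Fl|_X} \nu A^e$. The integrand has constant sign, and it is nonzero wherever $A$ is positive on $X$ and the locally defined map $\Fl|_X \to \cD$ is a submersion.

Take a general point $(C,p) \in X$. Since $c \leq g-3$, the curve $C$ is not hyperelliptic. Let $N \subset H^0(2K_C)$ be the annihilator of the image of $TX$ in $T\cM_g$; it has dimension at most $c$. Modulo the directions along the fiber of $\Fl$, the differential of $\Fl|_X \to \cD$ is dual to the multiplication map
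$$
L_2 \cdot H^0(K_C) \to H^0(2K_C)/N,
$$
where the source is a $(2g-1)$-dimensional subspace of $\operatorname{Sym}^2 H^0(K_C)$. By Lemma \ref{l_pencil}, this map is injective for general $L_2$.
\end{proof}

\subsection{Avoiding obstructions}
Fix $k \geq 2$ with $g \geq 30k^{3/2}$, and put
$$
h = 3k, \qquad r = \lfloor \sqrt{2k} \rfloor, \qquad n = 2rh + k, \qquad N = g-h+1.
$$
Since $11k + 12rk \leq 30k^{3/2}$, we have $N - 2n \geq 2h-1$.

\begin{lemma} \label{l_rank}
If $X$ is a component of $\Ob$ of codimension less than $k$, then every point of $X$ has an obstruction of rank at most $r$.
\end{lemma}
\begin{proof}
The condition is closed, so consider a general point of $X$. Near it the gap sequence is constant along $X$, so every conormal vector pulls back to a covector that annihilates $TX$. The pullback map on conormal vectors therefore has rank less than $k$, and it is not injective. If the Young diagram has more than $k$ boxes, restrict this map to a Young subdiagram with $k$ boxes. In either case we find an obstruction supported on a Young diagram with at most $k$ boxes. A Young diagram that supports a matrix of rank $s$ has at least $s(s+1)/2$ boxes, so $s \leq r$.
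\end{proof}

Consider a smooth curve $C$ of genus $h$, with a point $p$ and $N$ further distinct points. Label $2n$ of these $x_1,y_1,\dots,x_n,y_n$, and let $D$ be the sum of all $N$. The line bundle $L = K_C(D)$ has degree $g+h-1 < 2g$. So $E = H^0(L)$ is a $g$-dimensional subspace of the space $J$ of jets at $p$. Call the configuration \emph{bad} if $E$ has a nonzero conormal vector $\alpha$, of rank at most $r$, such that
\begin{equation} \label{eq_bad}
\alpha\big(H^0(L(x_j))\big) \subseteq H^0(L(-y_j)) \quad \mbox{for } j = 1,\dots,n.
\end{equation}

\begin{lemma} \label{l_bad}
The bad configurations form a constructible subset of $\cM_{h,N+1}$ of codimension at least $k$.
\end{lemma}
\begin{proof}
Fix $(C,p)$. Whether a configuration is bad depends only on the isomorphism class of $L$ and on the points $x_j,y_j$. The map from configurations to $\Pic^{g+h-1}(C) \times C^{2n}$ recording these data is a submersion, because no nonzero holomorphic differential vanishes at the remaining $N-2n \geq 2h-1$ points. So we may fix $L$, and bound the codimension in $C^{2n}$.

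By Riemann--Roch, $E \cap J^{\geq g+h} = 0$ and $E + J^{\geq g-h} = J$. Hence every conormal vector factors through a map
$$
J/(E + J^{\geq g+h}) \to E \cap J^{\geq g-h}
$$
between spaces of dimension $h$. Those of rank at most $r$ depend on at most $2rh$ parameters.

Fix such an $\alpha \neq 0$. The spaces $H^0(L(x))$, for $x \neq p$, together span $J$: for distinct points, their sum is $H^0(L(\sum x))$, which surjects onto $J$ once there are enough points. So the pairs $(x,y)$ with $\alpha(H^0(L(x))) \subseteq H^0(L(-y))$ form a proper closed subset of $(C \setminus \{p\})^2$. The bad locus in $C^{2n}$ therefore has dimension at most $2rh + n = 2n-k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_ob}]
Suppose that $\Ob$ has a component $X$ of codimension $c < k$. Let $\cN$ be the moduli space of configurations as above, together with a nonzero tangent vector at each of the $N$ points. It is a manifold, and a classifying space for the mapping class group of a surface of genus $h$ with $N$ boundary circles and one marked point.

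Gluing on a sphere with $N$ holes defines a homotopy class of maps $\cN \to \cM_{g,1}$. By Harer stability \cite{harer}, in the improved range given in \cite{wahl}, it induces isomorphisms on homology in degrees at most $\frac23(h-1)$, and in particular in degree $2c$. So by Lemma \ref{l_class}, there is a $2c$-cycle in $\cN$ whose image pairs nontrivially with $[X]$. By Lemma \ref{l_bad} and general position, we may assume that its compact support $P$ contains no bad configuration. We will realize the gluing map on $P$ in such a way that it misses $X$, which is a contradiction.

Choose a tree whose vertices are the $N$ points, in which each $y_j$ is a leaf adjacent to $x_j$. Allow the two ends of each edge to move independently on $C$, near their original positions. Let $E' \subset J$ be spanned by $H^0(K_C)$ and, for each edge, a differential with simple poles at its two ends. This space depends holomorphically on the $2(N-1)$ ends. At the original positions it is $E$. When the ends are distinct, it is the space of dualizing differentials on the irreducible nodal curve of genus $g$ obtained by identifying the ends of each edge.

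Move only the end $x_j$ of the edge $x_jy_j$, starting from the original positions. Up to a nonzero scalar, the derivative $\dot{E}$ sends $\omega$ to $(\res_{y_j}\omega)\beta_j$, where $\beta_j$ is a differential with a double pole at $x_j$ and no other poles. The form $\beta_j$ spans $H^0(L(x_j))/E$. Hence $\tr(\alpha\dot{E}) = 0$ if and only if the $j$th condition in (\ref{eq_bad}) holds.

Over $P$, choose continuously varying local coordinates at the $N$ points, normalized by the tangent vectors. Place the ends of the edges at fixed distinct multiples of a small number $\eps$ in these coordinates. For $\eps$ small enough, none of the resulting nodal curves has an obstruction of rank at most $r$. Otherwise we could normalize such obstructions and take a limit as $\eps \to 0$. This would give a nonzero conormal vector for some $E$, of rank at most $r$, annihilating all motions of the ends. The corresponding point of $P$ would be bad.

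Fix such an $\eps$, and smooth all the nodes by plumbing in the same coordinates, with a small constant parameter. Since $P$ is compact, the smooth curves so obtained still have no obstruction of rank at most $r$. By Lemma \ref{l_rank}, they do not lie in $X$. Topologically we have replaced $N$ framed discs by a fixed sphere with $N$ holes, so this family realizes the gluing map.
\end{proof}

\section{The cohomology of $\cM^S_{g,1}$} \label{s_msg}

The main theorem now follows by combining Theorem \ref{t_lefschetz} with transversality away from $\Ob$.

\begin{thm} \label{t_main}
Let $S$ be a numerical semigroup of genus $g$, with gap sequence $b$ and weight $w$. Let $c = \min(g,\codim \Ob)$. For every local system $\cA$ on $\Sigma_b$, the restriction maps
$$
H^i(\Sigma_b,\cA) \to H^i(\cM^S_{g,1},\cA) \to H^i(\cM^S_{g,1} \setminus \Ob,\cA)
$$
are bijective for $i \leq c-w-2$. In particular, they are bijective if $g \geq 30(w+i+2)^{3/2}$.
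\end{thm}
\begin{proof}
Write $\sigma = \sigma_{2g}$, and let $\cK$ be the derived direct image of $\cA$ under $\Sigma_b \hookrightarrow F_{2g}$. By (D1), it has depth at least $\dim F_{2g} - w$. Consider
$$
H^i(\Sigma_b,\cA) = H^i(F_{2g},\cK) \to H^i(\cM_{g,1},\sigma^*\cK) \to H^i(\cM_{g,1} \setminus \Ob,\sigma^*\cK).
$$
The first arrow is bijective for $i \leq g-w-2$, by Theorem \ref{t_lefschetz}. By (D2), $\sigma^*\cK$ has depth at least $3g-2-w$, so (D3) shows that the second is bijective for $i \leq c-w-2$.

Away from $\Ob$, the section $\sigma$ is transverse to all Schubert strata, so pullback by $\sigma$ commutes with this direct image. The last group is therefore $H^i(\cM^S_{g,1} \setminus \Ob,\cA)$. This proves that the composite of the two maps in the theorem is bijective.

Finally, $\cM^S_{g,1}$ is locally cut out of $\Sigma_b$ by $2g^2$ equations, so the restriction of $\cA$ to it also has depth at least $3g-2-w$. By (D3), the second map in the theorem is bijective, and hence so is the first. The last sentence follows from Proposition \ref{p_ob}.
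\end{proof}

Let $\cA_\cT$ be the direct image of $\ZZ$ under the covering $\cT_{g,1} \to \cM_{g,1}$. It is a local system, and for a variety over $\cM_{g,1}$, cohomology with coefficients in $\cA_\cT$ is the integral cohomology of the pullback to $\cT_{g,1}$.

\begin{proof}[Proof of Theorem \ref{t_intro}]
Theorem \ref{t_main} with $i = 0$ shows that the smooth locus $\cM^S_{g,1} \setminus \Ob$, of codimension $w$, is nonempty and connected. It is dense, since every component of $\cM^S_{g,1}$ has codimension at most $w$. So $\cM^S_{g,1}$ is irreducible of codimension $w$.

For part (2), take $\cA = \cA_\cT$. Since $\cT_{g,1}$ is contractible, Lemma \ref{l_frame} shows that the pullback of $\Sigma_b$ to $\cT_{g,1}$ is homotopy equivalent to $U(g)$.

For part (1), take $\cA = \QQ$. In degrees at most $\frac23(g-1)$, the rational cohomology of $\cM_{g,1}$ is the polynomial ring $R = \QQ[\psi,\kappa_1,\kappa_2,\dots]$ \cite{mw,loo96,wahl}. In degrees at most $k$, the cohomology of the bundle in Lemma \ref{l_frame} is therefore that of the Koszul complex $R \otimes \Lambda[y_1,\dots,y_g]$, where $y_j$ has degree $2j-1$ and
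$$
dy_j = \ch_j(\EE) - \frac{b_1^j + \cdots + b_g^j}{j!}\, \psi^j.
$$
By Mumford's formula \cite{mum83}, $\ch_j(\EE)$ is a nonzero multiple of $\kappa_j$ for odd $j$, and is zero for even $j > 0$. So the $y_j$ with $j$ odd eliminate the odd kappa classes, and $y_2$ imposes $\psi^2 = 0$. For even $j \geq 4$, subtracting a suitable multiple of $\psi^{j-2}y_2$ from $y_j$ gives a cocycle $\beta_{2j-1}$. These cocycles generate the exterior factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_closed}]
For part (1), let $\cK$ be the derived direct image of $\cA_\cT$ from $\Sigma_b$ to $F_{2g}$. Its zeroth cohomology sheaf contains the restriction of $\cA_\cT$ to $\overline{\Sigma}_b$. The fibers of $\Sigma_b$ are connected, so $H^0(F_{2g},\cK) = \ZZ$. The map of Theorem \ref{t_lefschetz} thus factors in degree zero as
$$
\ZZ \to H^0(\cW_b,\cA_\cT) \hookrightarrow H^0(\cM_{g,1},\sigma_{2g}^*\cK).
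$$
For $w \leq g-2$ the composite is bijective, so $H^0(\cW_b,\cA_\cT) = \ZZ$.

For part (2), put $w = r(g-n+r)$. The residue pairing identifies $\cO(np)/\cO$ with $J_n^*$, and $H^0(\cO_C(np))/\CC$ with the annihilator of the image of $\sigma_n$. Let $\widetilde{F}$ be the space of pairs $(v,V)$, where $v \in F_n$ and $V \subseteq J_n^*$ is an $r$-dimensional subspace annihilating the image of $v$. It is a vector bundle over $\Gr(r,J_n^*)$, of total dimension $\dim F_n - w$. The pullback of the projection $\pi: \widetilde{F} \to F_n$ along $\sigma_n$ is $\cG^r_n$.

The locus where $v$ has cokernel of dimension $r+a$ has codimension $a(g-n+2r+a)$ in $\pi(\widetilde{F})$, and the fibers over it have dimension $ra$. Since $n \leq g$, the map $\pi$ is semismall. By (D1), Theorem \ref{t_lefschetz} applies to $R\pi_*\cA$, for any local system $\cA$ pulled back from the Grassmann bundle. The result follows by proper base change.
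\end{proof}

\section{The stable range} \label{s_range}

The exponent $3/2$ enters only through the count of conormal vectors in Lemma \ref{l_bad}. By Theorem \ref{t_main}, any linear lower bound on the codimension of $\Ob$ would give Theorem \ref{t_intro} in a linear range.

That bound cannot be as large as $g$. A stratum whose semigroup is not primitive has codimension less than its weight \cite{eh}, so it lies in $\Ob$, and such strata occur in codimension about $g/2$. For them the natural invariant is the effective weight. Pflueger conjectures that it is the codimension of every component of codimension less than $g$ \cite{pfl18}. Theorem \ref{t_lefschetz} reaches the same threshold, which suggests a topological companion to that conjecture.

\begin{qu}
Is there an analog of the space $\Sigma_b$ for non-primitive semigroups, which computes $H^i(\cM^S_{g,1})$ whenever the effective weight of $S$ is at most $g-i-2$?
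\end{qu}

\end{document}
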